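\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\boldsymbol X}
\newcommand{\f}{\boldsymbol f}
\newcommand{\w}{\boldsymbol w}
\newcommand{\x}{\boldsymbol x}
\newcommand{\y}{\boldsymbol y}
\newcommand{\ord}{\operatorname{ord}}
\numberwithin{equation}{section}

\title[Mahler's method without functional equations]{Mahler's method without functional equations: a polynomial form of Cobham's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

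\begin{document}

\begin{abstract}
We develop a form of Mahler's method that needs no functional equation and whose cost is polynomial in the number of power series involved. Its main consequence is a quantitative strengthening of the fact that algebraic irrational numbers are not automatic. If the base-$b$ expansion of an algebraic number of degree $D\geq 2$ is cut into consecutive blocks of length $n$, these blocks span a vector space of dimension at least $cn^{1/(4D+1)}$. The bound is effective and holds for every $n$, and a power bound persists when the first $\exp(n^{1-\varepsilon})$ blocks are discarded. We also show that such a number uses at least $c(\log b)^{1/(4D+1)}$ different digits in base $b$, and we give applications to codings of rotations and to expansions without long repetitions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

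In 1968, Cobham \cite{Co68} conjectured that no finite automaton generates the base-$b$ expansion of an algebraic irrational number. This was proved by Adamczewski and Bugeaud \cite{AB07} (see also \cite{ABL}) with the Subspace Theorem, and later with Mahler's method by Philippon \cite{Ph} and by Adamczewski and Faverjon \cite{AF17}. The latter authors then applied Mahler's method in several variables to automatic numbers in different bases \cite{AF18}, and settled the main conjecture of that paper in \cite{AF20}. Behind these works lies the question of how complex the digits of a number such as $\sqrt2$ must be. Each of the two methods has a restrictive hypothesis: the first needs long repetitions near the beginning of the expansion, and the second needs an exact functional equation. Here we give a method that needs neither, and we use it to obtain lower bounds of power type.

Let $b\geq2$ be an integer, and let $\xi=\lfloor\xi\rfloor+\sum_{j\geq1}a_jb^{-j}$ be the base-$b$ expansion of a real number. We cut it into blocks of length $n$, discard the first $N$ blocks, and set
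$$
\rho(n,N):=\dim_\Q{\rm Vect}_\Q\left\{(a_{hn+1},\ldots,a_{hn+n})\mid h\geq N\right\}.
$$
This is also the dimension of the space spanned by the $n$ subsequences $(a_{hn+i})_{h\geq N}$, $1\leq i\leq n$. It is thus a lower bound both for the number of different blocks and for the number of different subsequences. If the expansion is $q$-automatic, then $\rho(q^m,N)$ is bounded independently of $m$ and $N$. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $\xi$ be a real algebraic number of degree $D\geq2$, and let $b\geq2$. There is an effectively computable $c=c(\xi,b)>0$ such that
$$
\rho(n,N)\geq c\left(\frac{n}{\log N}\right)^{1/(4D+1)}
$$
for all integers $n\geq1$ and $N\geq2$.
\end{thm}

This goes beyond Cobham's conjecture in two directions.

\begin{itemize}
\item[(A)] For fixed $N$, the lower bound is a \emph{power of $n$}. Thus the $q$-kernel of the expansion of an algebraic irrational number is not merely infinite, but grows exponentially. For comparison, the known quantitative refinements of \cite{AB07} gain a power of $\log n$, for infinitely many $n$ (see Section \ref{sec:kernel}).

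\medskip

\item[(B)] The lower bound tends to infinity as soon as $\log N=o(n)$. To prove that an irrational number is transcendental, it is thus enough to find a simple structure in blocks that are slightly longer than the \emph{logarithm} of their position. Section \ref{sec:ex} gives examples to which neither of the two earlier methods applies.
\end{itemize}

The method is uniform in the base, which leads to our second result. By the height of an algebraic number, we mean the largest modulus of the coefficients of its minimal polynomial over $\Z$.

\begin{thm}\label{thm:digits}
Let $D\geq2$. There are effectively computable positive numbers $c$ and $\delta$, depending only on $D$, with the following property. Let $b\geq2$, and let $\xi\in(0,1)$ be an algebraic irrational number of degree at most $D$ and of height $H$.
\begin{itemize}
\item[{\rm (i)}] The number of different digits in the base-$b$ expansion of $\xi$ is at least
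$$
c\left(\frac{\log b}{\log\log(16H)}\right)^{1/(4D+1)}.
$$
\item[{\rm (ii)}] If $b^\delta\geq2$ and $H\leq\exp(b^\delta)$, then one of these digits exceeds $b^\delta$.
\end{itemize}
\end{thm}

Both theorems follow from a statement about arbitrary power series with bounded integer coefficients. Given $S\subset\N=\{0,1,\ldots\}$, we write $JS$ for the set of sums of $J$ elements of $S$. A polynomial or a power series is \emph{supported in $S$} if all the exponents of $z$ that occur in it belong to $S$.

\begin{defi}
A set $S\subset\N$ is \emph{$(N,J,n)$-admissible} if it contains $0$, if it meets every set of $N$ consecutive natural numbers, and if any two distinct elements of $JS$ differ by at least $n$.
\end{defi}

The set $\N$ is $(N,J,1)$-admissible for all $N$ and $J$, and this is the only case needed for Theorems \ref{thm:main} and \ref{thm:digits}.

\begin{thm}\label{thm:general}
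Let $D\geq2$. There is an effectively computable positive integer $C=C(D)$ with the following property. Let $b,d,N\geq2$ and $n\geq1$ be integers such that
\begin{equation}\label{eq:hyp}
n\log b\geq Cd^{4D+1}\log N.
\end{equation}
Let $S$ be an $(N,Cd^{3D-1},n)$-admissible set. Let $f_1,\ldots,f_d\in\Z[[z]]$ be supported in $S$, with coefficients of modulus at most $N$, and let $w_1,\ldots,w_d$ be integers of modulus at most $b^N$. Then
$$
\left|\xi-\sum_{i=1}^dw_if_i(1/b)\right|>b^{-K},\qquad K:=N^{Cd^{D+2}},
$$
for every real algebraic irrational number $\xi$ of degree at most $D$ and of height at most $b^N$.
\end{thm}

Other admissible sets come from rotations. Codings of rotations by finitely many intervals have linear block complexity, and are therefore covered by \cite{AB07}. We can now allow a Cantor set of discontinuities.

\begin{thm}\label{thm:rotation}
Let $\theta$ be an irrational real number that is not a Liouville number, and let $x\in\R$. Let $\varphi:\R/\Z\to\{0,\ldots,b-1\}$ be locally constant outside a closed set of lower box dimension zero. Then $\sum_{j\geq0}\varphi(x+j\theta)b^{-j}$ is either rational or transcendental.
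\end{thm}

\begin{rem}
Theorem \ref{thm:main} concerns blocks that start at multiples of $n$. It gives no new lower bound for the number of all blocks of length $n$. Likewise, Theorem \ref{thm:digits} concerns large bases, and Problem \ref{prob:Mahler} below remains open. We have not tried to optimize the exponent $4D+1$.
\end{rem}

Section \ref{sec:problems} presents the two problems that motivate this work, together with earlier results and an outline of the method. In Section \ref{sec:Fatou}, we establish an effective version of a theorem of Fatou, which is used in Section \ref{sec:proof} to prove Theorem \ref{thm:general}. Theorems \ref{thm:main} and \ref{thm:digits} are deduced in Section \ref{sec:bases}, and Theorem \ref{thm:rotation} in Section \ref{sec:rotation}. The last section contains two examples.

\section{Two problems about the digits of algebraic numbers}\label{sec:problems}

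\subsection{Automatic sequences and their kernel}\label{sec:kernel}

The $q$-kernel of a sequence $(a_j)$ is the set of its subsequences $(a_{hq^m+i})_h$, where $m\geq0$ and $0\leq i<q^m$. A sequence is $q$-automatic exactly when its $q$-kernel is finite (see \cite{AS}). Cobham's conjecture thus has a natural quantitative form.

\begin{prob}
Let $\xi$ be an algebraic irrational real number. How fast does $\rho(n,N)$ grow with $n$?
\end{prob}

If $\xi$ is normal, as one expects, then $\rho(n,N)=n$. The Subspace Theorem gives $\rho(n,0)\to\infty$, without an effective rate. Indeed, if $\rho(n,0)\leq r$, then there are at most $b^r$ different blocks, so two of the first $b^r+1$ blocks coincide. By the criterion of \cite{ABL}, this can happen for only finitely many $n$.

Quantitative versions of this argument have been developed for the number $p(n)$ of all blocks of length $n$. Bugeaud and Evertse \cite{BE} proved that $p(n)>n(\log n)^\eta$ infinitely often when $\eta<1/11$. Stephan \cite{St} recently reached every $\eta<1/2$, and explained why that is the limit of the method. To our knowledge, no lower bound of power type was known for $\rho(n,0)$, or even for the number of different blocks $(a_{hn+1},\ldots,a_{hn+n})$.

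\subsection{Missing digits}

The second problem was raised by Mahler \cite{Ma84} for the middle-third Cantor set.

\begin{prob}\label{prob:Mahler}
Show that all $b$ digits occur in the base-$b$ expansion of an algebraic irrational real number.
\end{prob}

A block of length $n$ in base $b$ is a digit in base $b^n$, so the two problems are closely related. By Theorem \ref{thm:digits}, a counterexample of bounded degree that uses a bounded number of digits must have height at least $\exp(b^{c})$, for some $c>0$, when $b$ is large.

\subsection{The role of Mahler's method}

The proofs of Cobham's conjecture in \cite{Ph,AF17} lift a relation between values to a relation between functions, and then descend to $\Q$. We keep this general plan, but carry it out differently. Suppose that $\xi=\sum_iw_if_i(1/b)$ is a root of an irreducible polynomial $P$.

\begin{itemize}
\item[(I)] We lift the relation $P(\sum_iw_if_i(1/b))=0$ to relations between the $f_i$ that hold to a very high order at $z=0$. As in the work of Erd\H{o}s \cite{Er} and of Bailey, Borwein, Crandall, and Pomerance \cite{BBCP}, gaps in power series produce exact identities. We create the gaps with Siegel's lemma, at many different scales. A dimension count then takes the place of a zero estimate.

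\medskip

\item[(II)] Elimination produces polynomials of exponential size in $d$, which may vanish at $1/b$. We therefore specialize first and eliminate afterwards. This is possible because algebraicity can be expressed by a \emph{linear} condition of polynomial size, namely the vanishing of a differential. The idea of linearizing a specialization problem by means of differential forms comes from Ruppert's effective Bertini--Noether theorem \cite{Ru}.

\medskip

\item[(III)] At this point, $\xi$ is a rational combination of values of series that are algebraic to a very high order. By a theorem of Fatou \cite{Fa}, an algebraic series with bounded integer coefficients is rational. An effective form of this theorem gives rational approximations to $\xi$ that contradict Liouville's inequality.
\end{itemize}

\section{An effective version of Fatou's theorem}\label{sec:Fatou}

The \emph{length} $L(P)$ of a polynomial $P$, in any number of variables, is the sum of the moduli of its coefficients. We write $\ord$ for the order at $z=0$, and $\overline B(\zeta,r)$ for the closed disc of center $\zeta$ and radius $r$.

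\begin{prop}\label{prop:Fatou}
There is an effectively computable absolute constant $k_0$ with the following property. Let $k\geq k_0$ and $\omega$ be integers with $1\leq\omega\leq e^k$. Let $G\in\Z[[z]]$ have coefficients of modulus at most $e^k$. Assume that some non-zero $\Theta\in\Z[z,T]$ satisfies
$$
\deg_z\Theta\leq\omega,\quad\deg_T\Theta\leq k,\quad L(\Theta)\leq e^k,\quad\ord\Theta(z,G(z))\geq k^{21}\omega.
$$
Then, for every integer $b\geq2$, there are integers $p$ and $q$ such that
$$
1\leq q\leq b^{2k^{15}\omega}\qquad\text{and}\qquad|qG(1/b)-p|\leq b^{-k^{16}\omega/2}.
$$
\end{prop}

It is essential for us that all the exponents are linear in $\omega$. A similar linear dependence on the number of branch points appears in Dimitrov's work \cite{Di}, where it comes from a capacity estimate. Our argument is more elementary.

We keep the assumptions of the proposition throughout this section, and all inequalities are understood for $k$ large enough. Set
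$$
M:=k^{11}\omega,\qquad\varepsilon:=\frac1{k^{16}\omega}=\frac1{k^5M},\qquad\gamma:=k^{21}\omega,\qquad E:=e^{2k^2}.
$$
Since $\gamma>\omega$, the degree $R$ of $\Theta$ in $T$ is positive. Let $\theta(z)$ be the coefficient of $T^R$ in $\Theta$, and set
$$
F:=\theta G,\qquad\Psi(z,T):=\theta^{R-1}\Theta(z,T/\theta)\in\Z[z,T].
$$
The polynomial $\Psi$ is monic in $T$, with $\deg_z\Psi\leq k\omega$, $L(\Psi)\leq e^{k^2}$, and $\ord\Psi(z,F)\geq\gamma$. For $|z|\leq1-1/\gamma$, we have $|F(z)|\leq e^{2k}\gamma\leq e^{4k}$, and thus $|\Psi(z,F(z))|\leq e^{5k^2}$. As $\gamma\varepsilon=k^5$, the Schwarz lemma gives
\begin{equation}\label{eq:Schwarz}
|\Psi(z,F(z))|\leq4e^{5k^2-k^5/2}\leq e^{-k^5/3}\qquad\text{for }|z|\leq1-\varepsilon/2.
\end{equation}
For $|z|\leq1+2/M$, the length of $\Psi(z,\cdot)$ is at most $e^{k^2+1}$, and hence so is the modulus of each of its roots.

Let $\Sigma$ be the set of zeros of the discriminant, with respect to $T$, of the square-free part of $\Psi$. It has at most $2k^2\omega$ elements. On an open disc that misses $\Sigma$, we can write $\Psi=\prod_{i=1}^R(T-\tau_i(z))$ with holomorphic functions $\tau_i$. Let $\Gamma$ be the circle $|z|=1-\varepsilon$. We say that $\zeta\in\Gamma$ is \emph{good} if $|\zeta-\sigma|\geq2/M$ for all $\sigma\in\Sigma$.

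Our first lemma says that, at a good point, $F$ behaves as if it could be continued across the unit circle.

\begin{lem}\label{lem:good}
If $\zeta\in\Gamma$ is good and $0\leq j\leq k^3$, then $|F^{(j)}(\zeta)|/j!\leq2EM^j$.
\end{lem}

\begin{proof}
Consider the roots $\tau_i$ on the open disc of center $\zeta$ and radius $2/M$, and set $\phi_i:=(F-\tau_i)/E$. On $\overline B(\zeta,\varepsilon/2)$, we have $|\phi_i|\leq1$ and, by \eqref{eq:Schwarz}, $|\phi_1\cdots\phi_R|\leq e^{-k^5/3}$. Since $R\leq k$, there is an index $i$ such that the mean of $\log|\phi_i|$ on the boundary of this disc is at most $-k^4/3$.

The function $\log|\phi_i|$ is subharmonic and non-positive, and the Poisson kernel is at least $1/3$ on the disc of half the radius. Hence $|\phi_i|\leq e^{-k^4/9}$ on $\overline B(\zeta,\varepsilon/4)$. We apply Cauchy's inequality to $\tau_i$ with radius $1/M$, and to $F-\tau_i$ with radius $\varepsilon/4$. This gives
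$$
\frac{|F^{(j)}(\zeta)|}{j!}\leq EM^j+Ee^{-k^4/9}(4k^5M)^j\leq2EM^j
$$
for $j\leq k^3$.
\end{proof}

The remaining points of $\Gamma$ are handled by an auxiliary polynomial.

\begin{lem}\label{lem:cutoff}
There is a non-zero polynomial $\lambda_0$ of degree less than $M$, with coefficients in $\{-1,0,1\}$, such that $|\lambda_0|\leq e^{-k^4}$ on $\overline B(\zeta,1/M)$ for every $\zeta\in\Gamma$ that is not good.
\end{lem}

\begin{proof}
Let $\Sigma'$ be the set of $\sigma\in\Sigma$ with $|\sigma|\leq1+2/M$. It is enough to obtain the bound on the discs $\overline B(\sigma,3/M)$, $\sigma\in\Sigma'$. Every polynomial $\lambda$ of degree less than $M$ with coefficients in $\{-1,0,1\}$ satisfies
\begin{equation}\label{eq:lambda}
|\lambda(z)|\leq e^8M\leq e^{2k}\qquad\text{for }|z|\leq1+8/M.
\end{equation}
For $\sigma\in\Sigma'$, we can thus write $\lambda(\sigma+6u/M)=\sum_jc_j(\lambda,\sigma)u^j$, with $|c_j(\lambda,\sigma)|\leq e^{2k}$.

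There are at most $4k^6\omega$ pairs $(j,\sigma)$ with $j<2k^4$ and $\sigma\in\Sigma'$. The disc $\overline B(0,e^{2k})$ can be covered by at most $e^{3k^4}$ sets of diameter at most $e^{-k^4}/4$. Since $2^M>e^{12k^{10}\omega}$, the pigeonhole principle gives two distinct polynomials of degree less than $M$, with coefficients in $\{0,1\}$, whose difference $\lambda_0$ satisfies $|c_j(\lambda_0,\sigma)|\leq e^{-k^4}/4$ for all these pairs. For $|u|\leq1/2$, we obtain
$$
|\lambda_0(\sigma+6u/M)|\leq\tfrac12e^{-k^4}+2e^{2k}4^{-k^4}\leq e^{-k^4}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Fatou}]
Set $j:=k^3$ and $W:=\lambda_0F=\sum_mc_mz^m\in\Z[[z]]$. We claim that
\begin{equation}\label{eq:W}
|W^{(j)}(\zeta)|/j!\leq E^2M^j\qquad\text{for all }\zeta\in\Gamma.
\end{equation}
By \eqref{eq:lambda}, we have $|\lambda_0^{(i)}(\zeta)|/i!\leq e^{2k}M^i$ for all $i$. If $\zeta$ is good, Lemma \ref{lem:good} and the Leibniz rule bound the left-hand side of \eqref{eq:W} by $2(j+1)e^{2k}EM^j$. Otherwise, Lemma \ref{lem:cutoff} gives $|W|\leq e^{-k^4}E$ on $\overline B(\zeta,\varepsilon/2)$, and Cauchy's inequality gives the bound $e^{-k^4}E(2k^5M)^j$. The claim follows in both cases.

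Set $m_0:=k^{15}\omega$ and $m_1:=k^{16}\omega=1/\varepsilon$. Cauchy's inequality on $\Gamma$ and \eqref{eq:W} yield
$$
\binom mj|c_m|(1-\varepsilon)^{m-j}\leq E^2M^j.
$$
For $m_0\leq m\leq m_1$, we have $(1-\varepsilon)^{m-j}\geq1/4$ and $\binom mj\geq(m/j)^j\geq(kM)^j$. Hence $|c_m|\leq4E^2k^{-k^3}<1$, that is, $c_m=0$. Thus $\lambda:=\lambda_0\theta$ has the following property.
\begin{itemize}
\item[$(*)$] It is a non-zero element of $\Z[z]$, of degree less than $m_0$ and of length at most $e^{3k}$, and the coefficient of $z^m$ in $\lambda G$ vanishes for $m_0\leq m\leq m_1$.
\end{itemize}

Suppose that $\lambda(1/b)=0$. Then $\lambda=(1-bz)\lambda_1$, where $\lambda_1\in\Z[z]$ and $L(\lambda)\geq(b-1)L(\lambda_1)$. The coefficients $u_m$ of $\lambda_1G$ are integers of modulus at most $e^{4k}$, and $u_m=bu_{m-1}$ for $m_0\leq m\leq m_1$. Since $b^{m_1-m_0}>e^{4k}$, they all vanish in this range, so $\lambda_1$ also satisfies $(*)$. Repeating this step, we may assume that $\lambda(1/b)\neq0$.

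Let $A$ be the part of $\lambda G$ of degree less than $m_0$, and set $q:=b^{m_0}\lambda(1/b)$ and $p:=b^{m_0}A(1/b)$. These are integers, and we may assume that $q>0$. Finally, $q\leq e^{3k}b^{m_0}\leq b^{2m_0}$ and $|qG(1/b)-p|\leq e^{4k}b^{m_0-m_1}\leq b^{-m_1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

We begin with a lemma on the specialization of linear systems. Assumption \eqref{eq:hyp} is used only through this lemma.

\begin{lem}\label{lem:spe}
Let $\mathcal M(z)$ be a matrix with at most $t$ rows. Assume that its entries belong to $\Z[z]$, have degree at most $\Delta$ and length at most $L$, where $L\geq1$, and are supported in a set $S'$ containing $0$. Assume also that distinct elements of $tS'$ differ by at least $n$, and that $t!L^t<b^n$. Then there are finitely many vectors in $\ker\mathcal M(z)$, with entries in $\Z[z]$, whose values at $1/b$ span $\ker\mathcal M(1/b)$ over $\Q$. Their entries have degree at most $t\Delta$ and length at most $t!L^t$, and are supported in $tS'$.
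\end{lem}

\begin{proof}
All minors of $\mathcal M(z)$ satisfy the last three conditions. Let $r$ be the rank of $\mathcal M(z)$, and let $V$ be a non-zero minor of size $r$ (with $V=1$ if $r=0$). Set $v:=\ord V$. At $z=1/b$, the lowest term of $V$ has modulus at least $b^{-v}$, while the others contribute at most $t!L^tb^{-v-n}<b^{-v}$. Hence $V(1/b)\neq0$, and $\mathcal M(1/b)$ has rank $r$.

Cramer's rule associates an element of $\ker\mathcal M(z)$ with each column outside $V$. Its entry is $V$ in that column, zero in the other columns outside $V$, and a minor of size $r$, up to sign, in the remaining ones. These vectors stay linearly independent at $1/b$, so their values form a basis of $\ker\mathcal M(1/b)$.
\end{proof}

\subsection{Choice of the parameters}

From now on, we work under the assumptions of Theorem \ref{thm:general}. Set $\alpha:=1/b$, $\f:=(f_1,\ldots,f_d)$, $\w:=(w_1,\ldots,w_d)$, and $\beta:=\w\cdot\f(\alpha)$. We argue by contradiction and assume that
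\begin{equation}\label{eq:absurd}
|\xi-\beta|\leq b^{-K}.
\end{equation}
Let $c$ be a large integer depending only on $D$, and set
$$
k:=N^{cd^2},\qquad\ell:=d^D\log k,\qquad s:=\binom{d+D}{D},\qquad t:=d\binom{d+2D-2}{2D-2}.
$$
In this section, the constants implied by $O$ depend only on $D$, and not on $c$. Thus $s=O(d^D)$ and $t=O(d^{2D-1})$. We first fix $c$, and then $C$, so that $k\geq k_0$ and the following rules hold in the finitely many instances where we use them.
\begin{itemize}
\item[(R1)] A quantity bounded by $e^{O(d^2)}N^{O(1)}\log k$ is at most $k$.
\item[(R2)] A quantity bounded by $e^{O(st\ell)}$ is less than $b^n$. This follows from \eqref{eq:hyp}, because $st\ell=O(cd^{4D+1}\log N)$.
\item[(R3)] Distinct elements of $(D+1)stS$ differ by at least $n$. This holds because $(D+1)st=O(d^{3D-1})$.
\end{itemize}
For $1\leq i\leq s+1$, we set
$$
\gamma_i:=k^{23i}\qquad\text{and}\qquad\omega_i:=k\gamma_i.
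$$
Then $\log\omega_i=O(\ell)=O(cd^{D+2}\log N)$. Increasing $C$, we may assume that $K\geq2\omega_{s+1}$.

Let $P\in\Z[T]$ be the minimal polynomial of $\xi$. With $\X=(X_1,\ldots,X_d)$, we write
$$
\Pi(\X):=P(\w\cdot\X)=\sum_\mu\pi_\mu\X^\mu,
$$
where $\mu$ runs over the $s$ exponents of total degree at most $D$. Since $|\xi|\leq1+b^N$, rule (R1) gives
\begin{equation}\label{eq:P}
L(\Pi)\leq b^k,\qquad\text{and}\qquad|P(x)|\leq b^k|x-\xi|\quad\text{whenever }|x-\xi|\leq1.
\end{equation}

\subsection{Lifting the relation}

The following lemma plays the role of the lifting theorem.

\begin{lem}\label{lem:lifting}
There are an integer $r$, $1\leq r\leq s$, and polynomials $g_1,\ldots,g_m\in\Z[z,\X]$, of degree at most $D$ in $\X$, with the following properties.
\begin{itemize}
\item[{\rm (i)}] Their coefficients in $\Z[z]$ have degree at most $s\omega_r$ and length at most $e^{O(s\ell)}$, and are supported in $(D+1)sS$.
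\item[{\rm (ii)}] The polynomial $\Pi$ is a $\Q$-linear combination of the $g_j(\alpha,\X)$.
\item[{\rm (iii)}] For every $j$, we have $\ord g_j(z,\f(z))\geq k^{22}\omega_r$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $i$, $1\leq i\leq s+1$. If $Q$ is a polynomial with coefficients in $\{-1,0,1\}$, then the coefficient of $z^h$ in $Q\f^\mu$ has modulus at most $N^D(h+1)^D$. There are at least $2^{\omega_i/N}$ polynomials $Q$ of degree less than $\omega_i$ that have coefficients in $\{0,1\}$ and are supported in $S$. With each of them, we associate the list of the coefficients of $z^h$ in $Q\f^\mu$, for all $\mu$ and all $h$ with $\omega_i\leq h<\omega_i+\gamma_i$. There are at most $e^{O(s\gamma_i\ell)}$ possible lists, which is less than $2^{k\gamma_i/N}$ by (R1).

Subtracting two polynomials with the same list, we find $Q_i\neq0$, of degree less than $\omega_i$, with coefficients in $\{-1,0,1\}$, and supported in $S$, such that
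$$
Q_i\f^\mu=A_{i,\mu}+E_{i,\mu},\qquad\deg A_{i,\mu}<\omega_i,\qquad\ord E_{i,\mu}\geq\omega_i+\gamma_i
$$
for all $\mu$. The polynomials $A_{i,\mu}\in\Z[z]$ are supported in $(D+1)S$ and have length at most $e^{O(\ell)}$. Moreover,
$$
|E_{i,\mu}(\alpha)|\leq e^{O(\ell)}b^{-\omega_i-\gamma_i}\leq b^{k-\omega_i-\gamma_i}.
$$
Now consider the identity
$$
b^{\omega_i}\sum_\mu\pi_\mu A_{i,\mu}(\alpha)=b^{\omega_i}Q_i(\alpha)P(\beta)-b^{\omega_i}\sum_\mu\pi_\mu E_{i,\mu}(\alpha).
$$
The left-hand side is an integer. By \eqref{eq:absurd} and \eqref{eq:P}, the right-hand side has modulus at most $2b^{\omega_i+k-K}+b^{2k-\gamma_i}<1$. Therefore
\begin{equation}\label{eq:exact}
\sum_\mu\pi_\mu A_{i,\mu}(\alpha)=0,\qquad1\leq i\leq s+1.
\end{equation}

The $s+1$ vectors $A_i:=(A_{i,\mu})_\mu\in\Q(z)^s$ are non-zero, since $A_{i,0}=Q_i$. So there is an $r$, $1\leq r\leq s$, such that $A_{r+1}$ belongs to the $\Q(z)$-span of $A_1,\ldots,A_r$. By (R2) and (R3), Lemma \ref{lem:spe} applies to the matrix with rows $A_1,\ldots,A_r$. Let $(g_{j,\mu})_\mu$, $1\leq j\leq m$, be the vectors it provides, and set $g_j:=\sum_\mu g_{j,\mu}\X^\mu$. Then (i) holds, and (ii) follows from \eqref{eq:exact}.

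By the choice of $r$, we also have $\sum_\mu g_{j,\mu}A_{r+1,\mu}=0$. Hence
$$
Q_{r+1}\,g_j(z,\f)=\sum_\mu g_{j,\mu}E_{r+1,\mu}
$$
has order at least $\omega_{r+1}+\gamma_{r+1}$. Since $\ord Q_{r+1}<\omega_{r+1}$ and $\gamma_{r+1}=k^{22}\omega_r$, this proves (iii).
\end{proof}

\subsection{Linear forms with zero differential}

We fix $r$ and $g_1,\ldots,g_m$ as in Lemma \ref{lem:lifting}. Let us say that $\y=(y_1,\ldots,y_d)\in\Z[z]^d$ is \emph{flat} if there are polynomials $u_j,v_{i,j}\in\Z[z,\X]$ such that
\begin{equation}\label{eq:flat}
y_i=\sum_{j=1}^mu_j\frac{\partial g_j}{\partial X_i}+\sum_{j=1}^mv_{i,j}g_j,\qquad1\leq i\leq d.
\end{equation}
This says that the differential of the linear form $\y\cdot\X$ vanishes modulo the relations $g_j$.

\begin{lem}\label{lem:flat}
The vector $\w$ is a $\Q$-linear combination of the values at $\alpha$ of flat vectors whose entries have degree at most $st\omega_r$ and length at most $e^{O(st\ell)}$.
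\end{lem}

\begin{proof}
We require that $\deg_{\X}u_j\leq D-1$ and $\deg_{\X}v_{i,j}\leq D-2$, and we compare the coefficients of the monomials in $\X$ in \eqref{eq:flat}. This gives a homogeneous linear system of $t$ equations, whose unknowns are the $y_i$ and the coefficients of the $u_j$ and $v_{i,j}$. Up to sign, each entry of its matrix $\mathcal M(z)$ is $0$, $1$, or a coefficient of some $g_j$ multiplied by a positive integer not exceeding $D$. By Lemma \ref{lem:lifting}(i), (R2), and (R3), we can apply Lemma \ref{lem:spe} to $\mathcal M(z)$. It thus suffices to show that the system specialized at $z=\alpha$ has a rational solution with $\y=\w$.

Since $P$ has simple roots, we have $UP'+VP=1$ for some $U,V\in\Q[T]$ with $\deg U\leq D-1$ and $\deg V\leq D-2$. As $\partial\Pi/\partial X_i=w_iP'(\w\cdot\X)$, we get
$$
w_i=U(\w\cdot\X)\frac{\partial\Pi}{\partial X_i}+w_iV(\w\cdot\X)\,\Pi,\qquad1\leq i\leq d.
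$$
By Lemma \ref{lem:lifting}(ii), we can write $\Pi=\sum_j\nu_jg_j(\alpha,\X)$ with $\nu_j\in\Q$. The required solution is given by $u_j=\nu_jU(\w\cdot\X)$ and $v_{i,j}=\nu_jw_iV(\w\cdot\X)$.
\end{proof}

Next we use Koll\'ar's effective Nullstellensatz \cite{Ko}, in the following form. \emph{Let $h_0,\ldots,h_m$ be polynomials in $d\geq2$ variables over a field, of degree at most $\Delta$, where $\Delta\geq3$. If they have no common zero over the algebraic closure of this field, then $1=\sum_jU_jh_j$ for some polynomials $U_j$ over the same field, with $\deg(U_jh_j)\leq\Delta^d$.}

\begin{lem}\label{lem:algebraic}
Let $\y$ be a flat vector satisfying the bounds of Lemma \ref{lem:flat}. Then the series $G:=\y\cdot\f$ satisfies the assumptions of Proposition \ref{prop:Fatou} with $\omega:=k\omega_r$.
\end{lem}

\begin{proof}
We view $g_1,\ldots,g_m$ and $g_0:=\y\cdot\X-T$ as polynomials in $\X$ over $\Q(z,T)$. Let $\Omega$ be an algebraic closure of this field, and let $\partial$ be the derivation of $\Omega$ that extends $\partial/\partial T$. If $\x\in\Omega^d$ were a common zero of $g_0,\ldots,g_m$, then \eqref{eq:flat} would give
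$$
1=\partial T=\sum_{i=1}^dy_i\,\partial x_i=\sum_{j=1}^mu_j(z,\x)\,\partial\bigl(g_j(z,\x)\bigr)=0.
$$
So there is no common zero, and Koll\'ar's theorem gives $1=\sum_{j=0}^mU_jg_j$ with $\deg_{\X}(U_jg_j)\leq(D+1)^d$.

This identity is a solvable linear system in the coefficients of the $U_j$. It has $R$ equations, where $R\leq((D+1)^d+1)^d=e^{O(d^2)}$. The entries of its matrix belong to $\Z[z,T]$. They have degree at most $1$ in $T$, degree at most $st\omega_r$ in $z$, and length at most $e^{O(st\ell)}$. Let $\Theta(z,T)$ be a non-zero minor of maximal size of this matrix. By Cramer's rule,
\begin{equation}\label{eq:Theta}
\Theta(z,T)=\sum_{j=0}^m\widetilde U_jg_j\qquad\text{with }\widetilde U_j\in\Z[z,T,\X].
\end{equation}
Rule (R1) shows that
$$
\deg_T\Theta\leq R\leq k,\qquad\deg_z\Theta\leq Rst\omega_r\leq\omega,
$$
and that $\log L(\Theta)\leq R\log R+O(Rst\ell)\leq k$. It also shows that $\omega\leq e^k$, and that the coefficients of $G$ have modulus at most $dNe^{O(st\ell)}\leq e^k$.

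Finally, we substitute $\X=\f(z)$ and $T=G(z)$ in \eqref{eq:Theta}. The term with $j=0$ vanishes, and Lemma \ref{lem:lifting}(iii) gives $\ord\Theta(z,G)\geq k^{22}\omega_r=k^{21}\omega$.
\end{proof}

We now combine these lemmas.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Set $\omega:=k\omega_r$. Among the flat vectors of Lemma \ref{lem:flat}, we choose $\y_1,\ldots,\y_h$, with $h\leq d$, whose values at $\alpha$ are linearly independent and span a space containing $\w$. The vectors $b^\omega\y_i(\alpha)$ and $\w$ have integer entries of modulus at most $b^{3\omega}$. By Cramer's rule, there are integers $\kappa_0\neq0$ and $\kappa_1,\ldots,\kappa_h$, of modulus at most $d!\,b^{(3d+1)\omega}\leq b^{k\omega}$, such that $\kappa_0\w=\sum_i\kappa_i\y_i(\alpha)$. With $G_i:=\y_i\cdot\f$, this gives
$$
\kappa_0\beta=\sum_{i=1}^h\kappa_iG_i(\alpha).
$$

By Lemma \ref{lem:algebraic}, Proposition \ref{prop:Fatou} applies to each $G_i$. Let $p_i$ and $q_i$ be the integers it provides, and set
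$$
x:=\frac1{\kappa_0}\sum_{i=1}^h\kappa_i\frac{p_i}{q_i}.
$$
This rational number has a denominator $q\leq|\kappa_0|q_1\cdots q_h\leq b^{3dk^{15}\omega}$. Since $K\geq\omega_{r+1}\geq k^{16}\omega$, assumption \eqref{eq:absurd} gives
$$
|\xi-x|\leq b^{-K}+d\,b^{k\omega-k^{16}\omega/2}\leq b^{-k^{16}\omega/4}.
$$
On the other hand, $P(x)\neq0$, because $P$ is irreducible of degree at least $2$. By \eqref{eq:P},
$$
b^{-3dDk^{15}\omega}\leq q^{-D}\leq|P(x)|\leq b^{k-k^{16}\omega/4}.
$$
This is impossible, since $k\geq20dD$ by (R1). Hence \eqref{eq:absurd} is false.
\end{proof}

\section{Expansions in integer bases}\label{sec:bases}

In this section and the next, $C$ denotes the constant of Theorem \ref{thm:general}. We use the following observation. Let $\xi$ have minimal polynomial $P$ of degree $D$, and let $u\neq0$ and $v$ be integers. Then $u\xi+v$ has degree $D$ and is a root of $u^DP((T-v)/u)$. Its height is therefore at most
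\begin{equation}\label{eq:height}
L(P)(1+|u|+|v|)^D.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $r:=\rho(n,N)$ and $B:=b^n$. Since $\xi$ is irrational, we have $r\geq1$. We may assume that $r\leq\sqrt n$, so that $r!\,b^r\leq B^2$.

Choose $i_1,\ldots,i_r$ such that the sequences $(a_{hn+i_j})_{h\geq N}$ form a basis of the space spanned by the $n$ subsequences. By Cramer's rule, there are integers $\Delta\neq0$ and $c_{i,j}$, of modulus at most $B^2$, such that
$$
\Delta\,a_{hn+i}=\sum_{j=1}^rc_{i,j}\,a_{hn+i_j},\qquad h\geq N,\quad1\leq i\leq n.
$$
Set $f_j(z):=\sum_{h\geq0}a_{(N+h)n+i_j}z^h$ and $w_j:=\sum_{i=1}^nb^{n-i}c_{i,j}$. Then $|w_j|\leq B^3$, and
$$
\xi':=\Delta B\left(B^N\xi-\lfloor B^N\xi\rfloor\right)=\sum_{j=1}^rw_jf_j(1/B).
$$
The number $\xi'$ has degree $D$. By \eqref{eq:height}, its height is at most $B^{c_1N}$, where $c_1\geq b$ is an effectively computable integer that depends only on $\xi$ and $b$.

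We now use Theorem \ref{thm:general} with $S=\N$, and with $(B,r+1,c_1N,1)$ in place of $(b,d,N,n)$, adding the zero series to $f_1,\ldots,f_r$. Its conclusion fails, so \eqref{eq:hyp} must fail too. Thus
$$
n\log b<C(r+1)^{4D+1}\log(c_1N),
$$
which gives the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]
We use Theorem \ref{thm:general} with $S=\N$ and $n=1$.

(i) Let $w_1,\ldots,w_d$ be the digits that occur in the expansion of $\xi$. We have $d\geq2$, since $\xi$ is irrational. Set $f_i(z):=\sum_{a_j=w_i}z^j$ and $N:=2+\lceil\log_2H\rceil$. Then $\xi=\sum_iw_if_i(1/b)$ and $H\leq b^N$. Hence $\log b<Cd^{4D+1}\log N$, and the result follows.

(ii) Set $\delta:=1/(2^{4D+1}C)$ and $N:=\lfloor b^\delta\rfloor\geq2$. Then \eqref{eq:hyp} holds with $d=2$, and $H\leq e^{2N}\leq b^N$. If all the digits were at most $N$, the choice $f_1=\sum_ja_jz^j$, $f_2=0$, and $w_1=w_2=1$ would contradict Theorem \ref{thm:general}.
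\end{proof}

Theorem \ref{thm:main} also has a computational meaning. Consider a deterministic automaton with output, which may have infinitely many states, and which reads the base-$q$ expansion of an integer starting from the least significant digit. Let $\sigma(m)$ be the number of states that it can reach after reading $m$ digits.

\begin{coro}
If such an automaton computes the $j$th base-$b$ digit of a real algebraic number of degree $D\geq2$ on every input $j\geq1$, then $\sigma(m)\geq cq^{m/(4D+1)}$ for some $c>0$ and all $m$.
\end{coro}

\begin{proof}
For $1\leq i<q^m$, the sequence $(a_{hq^m+i})_{h\geq2}$ depends only on the state reached after reading $i$, written with $m$ digits. Hence $\rho(q^m,2)\leq\sigma(m)+1\leq2\sigma(m)$, and Theorem \ref{thm:main} applies.
\end{proof}

Thus the memory must grow linearly with the number of digits read. This excludes, for instance, real-time machines with finitely many counters, for which $\sigma(m)$ grows polynomially. For an approach to machines with unbounded memory through the Subspace Theorem, see \cite{ACL}.

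\section{Application to codings of rotations}\label{sec:rotation}

Here the base is fixed, and the separation required in \eqref{eq:hyp} comes from the set $S$.

\begin{proof}[Proof of Theorem \ref{thm:rotation}]
Set $a_j:=\varphi(x+j\theta)$ and $f(z):=\sum_{j\geq0}a_jz^j$, and assume that $\xi:=f(1/b)$ is algebraic of degree $D\geq2$. Let $\|\cdot\|$ denote the distance to the nearest integer. There are $c_0>0$ and $\mu\geq1$ such that $\|m\theta\|\geq c_0m^{-\mu}$ for all $m\geq1$. Let $Z$ be the closed set outside which $\varphi$ is locally constant. We let $\varepsilon$ tend to zero along a sequence for which $Z$ can be covered by $d$ arcs of length $\varepsilon$, with $2\leq d\leq\varepsilon^{-o(1)}$. The implied constants below do not depend on $\varepsilon$.

By Dirichlet's theorem, there is a positive integer $q\leq1/\varepsilon$ with $\|q\theta\|\leq\varepsilon$. We also have $\|q\theta\|\geq c_0\varepsilon^\mu$. Considering the multiples of $q\theta$, we find an integer $N_0=O(\varepsilon^{-\mu-1})$, with $N_0>q$, such that for every $y$ the points $y+j\theta$, $0\leq j<N_0$, meet every closed arc of length $\varepsilon$. In particular,
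$$
S:=\{m\in\N\mid\|m\theta\|\leq3\varepsilon\}
$$
meets every set of $N_0$ consecutive natural numbers. Set $J:=Cd^{3D-1}$. The difference $m$ of two elements of $JS$ satisfies $\|m\theta\|\leq6J\varepsilon$. Hence $S$ is $(N_0,J,n)$-admissible, with
$$
n:=\left\lfloor\left(\frac{c_0}{6J\varepsilon}\right)^{1/\mu}\right\rfloor=\varepsilon^{-1/\mu+o(1)}.
$$

If $j\geq N_0$ and $a_j\neq a_{j-q}$, then $x+j\theta$ lies within $\varepsilon$ of $Z$, and thus in one of $d$ closed arcs $I_1,\ldots,I_d$ of length $3\varepsilon$. Choose integers $r_i$ with $0\leq r_i<N_0$ and $x+r_i\theta\in I_i$. If $j\geq N_0$ and $x+j\theta\in I_i$, then $j-r_i\in S$. Assigning each such $j$ to a single arc, we obtain
$$
(1-z^q)f(z)=A(z)+\sum_{i=1}^dz^{r_i}f_i(z),
$$
where $\deg A<N_0$, the series $f_i$ are supported in $S$, and all coefficients are integers of modulus less than $b$. Therefore
$$
(b^{N_0}-b^{N_0-q})\xi-b^{N_0}A(1/b)=\sum_{i=1}^db^{N_0-r_i}f_i(1/b).
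$$
The left-hand side has degree $D$. By \eqref{eq:height}, its height is at most $b^N$ for some integer $N=O(N_0)$, and we can take $N\geq\max(N_0,b)$. Since $d^{4D+1}\log N=\varepsilon^{-o(1)}$, assumption \eqref{eq:hyp} holds when $\varepsilon$ is small enough. This contradicts Theorem \ref{thm:general}.
\end{proof}

\section{Expansions without long repetitions}\label{sec:ex}

We conclude by illustrating point (B) of the introduction. For $j\geq16$, let $n(j)$ be the least power of $2$ that is at least $\log j\,\log\log j$, and set
$$
\mathcal E:=\{j\geq16\mid n(j)\text{ divides }j\}.
$$
The number of elements of $\mathcal E$ up to $x$ has order of magnitude $x/(\log x\,\log\log x)$. Let $(t_j)_{j\geq0}$ be the Thue--Morse sequence, so that $t_j$ is the sum of the binary digits of $j$ modulo $2$.

\begin{prop}\label{prop:ex}
Let $b\geq2$. The number $\sum_{j\geq1}a_jb^{-j}$ is transcendental in each of the following cases.
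\begin{itemize}
\item[{\rm (i)}] The digits $a_j\in\{0,\ldots,b-1\}$ vanish outside $\mathcal E$, and infinitely many of them are non-zero.
\item[{\rm (ii)}] We have $a_j\in\{0,1\}$ and $a_j\equiv t_j+e_j\pmod2$, where $(e_j)_{j\geq0}$ is any binary sequence such that $e_j=e_{j-1}$ for all positive $j\notin\mathcal E$.
\end{itemize}
\end{prop}

\begin{proof}
Let $n$ be a large power of $2$, and set $N:=\lceil\exp(2n/\log n)\rceil$. For $j\geq N$, we have $\log j\,\log\log j\geq n$. So every element of $\mathcal E$ beyond $N$ is a multiple of $n$. In case (i), this gives $\rho(n,N)\leq1$. In case (ii), we have
$$
a_{hn+i}\equiv t_i+t_h+e_{hn}\pmod2\qquad\text{for }h\geq N\text{ and }0\leq i<n,
$$
so that $\rho(n,N)\leq3$. Since $n/\log N\to\infty$, Theorem \ref{thm:main} shows that our number is not an algebraic irrational.

It is not rational either. In case (i), the expansion contains arbitrarily long runs of zeros and infinitely many non-zero digits. In case (ii), it contains arbitrarily long prefixes of the Thue--Morse word or of its complement, and these are cube-free.
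\end{proof}

\begin{rem}
The criteria based on the scarcity of non-zero digits \cite{Er,BBCP} give transcendence when there are only $x^{o(1)}$ of them up to $x$, for a sequence of $x$ tending to infinity. Case (i) allows $x^{1-o(1)}$ non-zero digits, at the price of a divisibility condition on their positions.

In case (ii), choose the values $e_j$, $j\in\mathcal E$, independently and uniformly at random. Two given blocks then coincide with probability at most $2^{-m}$, where $m$ is the number of elements of $\mathcal E$ covered by the later one. By the Borel--Cantelli lemma, almost surely, no block of length at least $(\log x)^3$ occurs twice among the first $x$ digits when $x$ is large. The criteria derived from the Subspace Theorem in \cite{ABL,BE,St}, and their refinement allowing mismatches \cite{Ng}, require repeated blocks of length $x^{1-o(1)}$. The classical form of Mahler's method applies to only countably many sequences. Hence neither applies to almost all of these numbers.
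\end{rem}

\end{document}
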